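\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tH}{\widetilde{\mathcal{H}}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\bb}{\boldsymbol{b}}
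\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sys}{sys}

\title[Fractal measures and the Teichm\"uller flow]{On equidistribution of fractal measures under the Teichm\"uller flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an interval exchange transformation with independent random lengths is almost surely generic for the Masur--Veech measure under the Teichm\"uller flow, as soon as the laws of the lengths are self-similar or Ahlfors regular of any positive dimension. This covers all product-type self-affine measures. We also extend the equidistribution theorem of Chaika and Eskin to Cantor sets of directions: for all contraction ratios outside one set of Hausdorff dimension zero, almost every direction in the Cantor set is generic on every translation surface.

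Both results come from an entropy argument that produces horocycle invariance. It uses neither a homogeneous structure on the space nor self-similarity of the measure.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\pi$ be an irreducible permutation of $d$ letters. A vector $\lambda\in\R^d_{>0}$ determines the interval exchange transformation that rearranges intervals of lengths $\lambda_1,\dots,\lambda_d$ according to $\pi$. We study the renormalization of this map when the lengths are drawn independently from measures of the following kind.

\begin{definition}\label{def: diffuse}
A probability measure on $\R$ is \emph{diffuse} if it is the law of a random variable $S$ for which there exist $C>1$ and finite $\sigma$-algebras $\cP_0\subset\cP_1\subset\cdots$ with the following property. Conditionally on any atom of $\cP_j$, the variable $S$ lies in an interval of length $Ce^{-j}$, and it falls in any given interval of length $C^{-1}e^{-j}$ with probability less than $1/2$.
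\end{definition}

\begin{remark}
A non-atomic self-similar measure of a finite contractive IFS is diffuse, with no separation condition: let $\cP_j$ record the shortest initial word with contraction ratio below $e^{-j}$. A compactly supported Ahlfors regular measure of positive dimension is also diffuse: use the dyadic cubes of \cite{Christ}. Thus products of diffuse measures include the product-type self-affine measures of Zhang \cite{Zhang}, as well as measures with no invariance property at all.
\end{remark}

Let $\cH$ be a stratum of area one translation surfaces of genus at least two. The group $G=\SL_2(\R)$ acts on $\cH$. We write
\[ g_t=\begin{pmatrix} e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad u(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad U=\{u(s):s\in\R\}. \]
A surface $x$ is \emph{generic} for a probability measure $m$ if
\[ \lim_{T\to\infty}\frac1T\int_0^T f(g_tx)\dd t=m(f),\qquad \forall\, f\in C_c(\cH). \]
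A vector $\bb\in\R^d$ is a \emph{suspension datum} if $\sum_{i\le k}b_i>0>\sum_{\pi(i)\le k}b_i$ for $1\le k<d$. The construction of Masur and Veech (see \cite{Yoccoz}) then gives a translation surface with sides $(\lambda_i,b_i)$, whose vertical flow suspends the interval exchange. Let $x(\lambda,\bb)$ be this surface rescaled to area one. We assume that $\pi$ is \emph{admissible}, meaning that the surface has no removable singularity. An example is $\pi=(d,d-1,\dots,1)$ with $d\ge4$. Let $m_\pi$ be the Masur--Veech probability measure on the component of the stratum containing these surfaces.

\begin{thm}\label{thm: iet}
Let $\pi$ be irreducible and admissible, and let $\sigma=\sigma_1\otimes\cdots\otimes\sigma_d$, where each $\sigma_i$ is a diffuse measure on $\R_{>0}$. Then for $\sigma$-almost every $\lambda$ and every suspension datum $\bb$, the surface $x(\lambda,\bb)$ is generic for $m_\pi$.
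\end{thm}

Our second theorem fixes the surface and varies the direction. By \cite{EM,EMM}, each orbit closure $\overline{Gx}$ is the support of a unique ergodic $G$-invariant probability measure $m_x$. For $c\in(0,1/2)$, let $\mu_c$ be the law of $\sum_{i\ge1}\omega_ic^{i-1}$, where the $\omega_i\in\{0,1\}$ are fair independent digits. This is the natural measure on the Cantor set of ratio $c$.

\begin{thm}\label{thm: directions}
Let $(\sigma^c)$ be one of the following families of measures:
\begin{itemize}
\item[(1)] $\sigma^c=\mu_c$, for $c\in(0,1/2)$;
\item[(2)] $\sigma^c$ is the image of $\sigma_1\otimes\sigma_2$ under $(s_1,s_2)\mapsto s_1+cs_2$, for $c\in\R$, where $\sigma_1,\sigma_2$ are given diffuse measures.
\end{itemize}
There is a set $\mathcal E$ of Hausdorff dimension zero such that for every $c\notin\mathcal E$, every stratum $\cH$ and every $x\in\cH$, the surface $u(s)x$ is generic for $m_x$ for $\sigma^c$-almost every $s$.
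\end{thm}

The set $\mathcal E$ depends neither on the surface nor on its genus, and the dimension of $\sigma^c$ may be arbitrarily small. The conclusion fails for an arbitrary single diffuse measure. Indeed, the directions with bounded $g_t$-orbit form an absolutely winning set \cite{CCM}, and such a set carries Ahlfors regular measures.

\medskip

The behavior of fractal measures under diagonal flows has been studied intensively on spaces of lattices, in connection with Mahler's question on Diophantine approximation in the Cantor set. Genericity of typical points was obtained by Hochman and Shmerkin \cite{HS} and by Simmons and Weiss \cite{SW}. Effective equidistribution was proved by Khalil and Luethi \cite{KL} for certain self-similar measures, and by B\'enard, He and Zhang \cite{BHZ1,BHZ2} for all irreducible ones. Aggarwal and Gorodnik \cite{AgG} and Zhang \cite{Zhang} then treated product measures and weighted flows. The random walk arguments in these works use the homogeneous structure: nearby orbits separate according to a product of independent matrices. On a stratum they separate according to the Kontsevich--Zorich cocycle, which depends on the very orbit one is trying to understand.

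On strata, Theorem \ref{thm: iet} for Lebesgue measure is the ergodicity theorem of Masur \cite{Masur} and Veech \cite{Veech82}. Chaika and Eskin \cite{CE} proved that Lebesgue almost every direction on every surface is generic. For fractal measures of directions, Veech \cite{Veech99} and Minsky and Weiss \cite{MW02,MW14} proved recurrence and unique ergodicity, and \cite{MW14} proposes the analogue of Mahler's question for interval exchanges. By \cite{AAEKMU}, the directions whose averages deviate by a fixed amount have dimension less than one, but that bound depends on the amount. To our knowledge, Theorems \ref{thm: iet} and \ref{thm: directions} are the first genericity results in arbitrary strata for fractal measures of small dimension.

Our results have two limitations. Unlike \cite{Zhang}, they give no rate. Also, Theorem \ref{thm: directions} does not decide whether a given parameter, such as $c=1/3$, belongs to $\mathcal E$. Theorem \ref{thm: iet} has no exceptional parameters.

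\bigskip

\noindent{\bf On the proof of Theorems \ref{thm: iet} and \ref{thm: directions}.}
By the classification of Eskin and Mirzakhani, the main task is to show that the limits of the empirical measures are $U$-invariant (Theorem \ref{thm: invariance}). In both theorems, changing the digits of the random point moves the renormalized surface essentially along $U$. The shape of the resulting fractal depends smoothly on a parameter $c$ which is constant in time. For interval exchanges, two lengths supply the digits and a third one serves as $c$.

An orbit produces information at a bounded rate. It therefore cannot keep repeating the digits of $c$ at all time scales (Lemma \ref{lemma: information}). Hence there are noticeably different parameters $c,c'$ which, with the same digits, produce the same local distribution on the stratum. We then change the future digits. This translates the two distributions by different amounts along $U$, and yet they must agree again. So the distribution is almost invariant under a nontrivial translation.

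The comparison of two futures is borrowed from the exponential drift method \cite{BQ,EM,EL}. A sublinear information bound was recently combined with such a comparison by Miller \cite{Miller}, for a different problem. The use of nearby parameters is inspired by the work of Hochman \cite{Hochman} and Wu \cite{Wu} on exceptional sets in fractal geometry. The new point is to take the drift from the parameter. This removes the need for any control of the Kontsevich--Zorich cocycle beyond the gap below its top exponent.

\bigskip

\noindent{\bf Applications.} We record three immediate consequences.
\begin{itemize}
\item[1.] Mahler's question for interval exchanges: for almost every interval exchange with permutation $\pi$ and all lengths in the middle thirds Cantor set, the Teichm\"uller orbit has the same statistics as for a Lebesgue typical one. In particular it is dense in its component.
\item[2.] Billiards: for $c$ outside a set of dimension zero and for every rational polygon whose unfolding has genus at least two, $\mu_c$-almost every inverse slope is a generic direction.
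\item[3.] Growth of the cocycle: along the orbits in both theorems, the upper growth rate of the $k$-th exterior power of the Kontsevich--Zorich cocycle is at most the sum of the top $k$ Lyapunov exponents of the limit measure. This follows from subadditivity, since the logarithm of the Hodge norm of the cocycle at a fixed time is bounded and continuous.
\end{itemize}

\bigskip

\noindent{\bf Structure of the paper.}
Section \ref{sec: prelim} contains the background on strata and reduces diffuse measures to Cantor measures. In Section \ref{sec: recurrence} we show that typical orbits lose no mass to the cusp or to smaller invariant submanifolds. In Section \ref{sec: main} we state Theorem \ref{thm: invariance} and deduce the two main theorems from it. Section \ref{sec: invariance} proves Theorem \ref{thm: invariance}.

\medskip

\noindent{\bf Notations.}
We write $a\ll b$ for $a=O(b)$, and $a\asymp b$ for $a\ll b\ll a$. Shannon entropy and mutual information are denoted by $\sH$ and $\sI$. For a subspace $V$ of a normed space, $\norm{w+V}$ is the distance from $w$ to $V$. A \emph{limit measure} of $x$ is a vague limit point of $\frac1T\int_0^T\delta_{g_tx}\dd t$ as $T\to\infty$.

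\section{Preliminaries}\label{sec: prelim}

\subsection{Period coordinates and hyperbolicity}

Write $\cH=\Gamma\backslash\tH$, where $\tH$ is the space of marked area one surfaces and $\Gamma$ is the mapping class group. Let $H$ be the first real cohomology of the surface relative to its singularities, with intersection form $\ip{\cdot,\cdot}$ and a fixed Euclidean norm $|\cdot|$. The horizontal and vertical periods $(A_y,B_y)\in H\times H$ of $y\in\tH$ satisfy $\ip{A_y,B_y}=1$ and are local coordinates. In these coordinates
\[ g_t(A,B)=(e^{t/2}A,e^{-t/2}B),\qquad u(s)(A,B)=(A+sB,B). \]
We use the same letter for a marked surface and its image in $\cH$. The length of the shortest saddle connection is denoted by $\sys$. The sets $\{\sys\ge\eps\}\subset\cH$ are compact.

For $w\in H\otimes\mathbb C$, let $\norm{w}_y$ be the supremum of $|w(\gamma)|/\mathrm{length}_y(\gamma)$ over the saddle connections $\gamma$ of $y$. This norm defines a complete $\Gamma$-invariant Finsler distance \cite[\S2.2.2]{AGY}, and
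\begin{equation}\label{eq: norms}
\norm{A_y}_y,\ \norm{B_y}_y\le1,\qquad \norm{w}_{g_ty}\le e^{|t|/2}\norm{w}_y,\qquad \norm{w}_{y'}\le e^{\dist(y,y')}\norm{w}_y .
\end{equation}
The last inequality is \cite[Proposition 5.5]{AvG}, and the others follow from the definition. Each $g\in G$ acts as a $\norm{g}^2$-Lipschitz map. A path along which $A$ is constant is called \emph{stable}. By \eqref{eq: norms}, its length does not increase under $g_t$, $t\ge0$.

\begin{lemma}\label{lemma: gap}
For every compact $K\subset\cH$ there are $C,\kappa>0$ such that the following holds. If the orbit segment from $y$ to $g_ty$, $t\ge0$, spends time at least $\tau$ in $K$, then for $w\in H$,
\begin{align}
\norm{w}_{g_ty}&\le Ce^{t/2-\kappa\tau}\norm{w}_y\qquad\text{if }\ip{A_y,w}=0,\label{eq: gap1}\\
\norm{w+\R B_y}_{g_ty}&\le Ce^{t/2-\kappa\tau}\norm{w}_y,\label{eq: gap2}\\
\norm{w+\R A_y}_{y}&\le Ce^{t/2-\kappa\tau}\norm{w}_{g_ty}.\label{eq: gap3}
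\end{align}
\end{lemma}

\begin{proof}
The function $t\mapsto e^{-t/2}\norm{w}_{g_ty}$ is non-increasing. By \cite[Proposition 4.3]{AvG}, there is $T(K)$ such that, if $\ip{A_y,w}=0$, this function is at least halved along any orbit segment which has endpoints in $K$ and spends time $T(K)$ in $K$. This gives \eqref{eq: gap1}. For \eqref{eq: gap2}, apply \eqref{eq: gap1} to $w-\ip{A_y,w}B_y$ from the first visit to $K$ onwards. At that visit its norm is $O_K(1)$ times that of $w$. The rotation by $\pi/2$ preserves the norms, reverses the flow and exchanges $\R A$ with $\R B$. It turns \eqref{eq: gap2} into \eqref{eq: gap3}.
\end{proof}

Suppose that one point of a stable path of finite length is generic for a probability measure. Then the whole path spends unbounded time in some compact set, and its length tends to zero by \eqref{eq: gap1}. Hence \emph{genericity is constant along stable paths}.

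\subsection{Affine invariant submanifolds}

\begin{thm}[{\cite[Theorem 1.4]{EM}, \cite[Theorem 2.1 and Proposition 2.16]{EMM}}]\label{thm: EM}
Every ergodic probability measure for the group generated by $U$ and $\{g_t\}$ is the $G$-invariant affine measure of an affine invariant submanifold. There are countably many such submanifolds, and every $G$-orbit closure is one of them.
\end{thm}

An affine invariant submanifold is closed and $G$-invariant. Its preimage in $\tH$ is locally a finite union of sets $\{y:A_y,B_y\in V\}$, where $V\subset H$ is a subspace. These subspaces are proper unless the submanifold is a component of $\cH$.

\subsection{Cantor measures}

Let $\Omega$ be the space of sequences $(\omega_i)_{i\ge1}$ in a finite alphabet containing a letter $0$, with the uniform Bernoulli measure $\PP$. We write $\omega\sim_j\omega'$ if the first $j$ letters agree, and $\cF_j$ for the $\sigma$-algebra of these letters. We put $\omega^{(j)}=(\omega_1,\dots,\omega_j,0,0,\dots)$.

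A map $S:\{0,1\}^\N\to\R$ is a \emph{Cantor map of step} $\theta>0$ if $|S(\omega)-S(\omega')|\asymp e^{-j\theta}$ whenever $\omega$ and $\omega'$ first differ in position $j+1$. Its law is called a \emph{Cantor measure}, and is Ahlfors regular of dimension $\theta^{-1}\log2$. The next lemma is in the spirit of the disintegration in \cite{GSSY}.

\begin{lemma}\label{lemma: decomposition}
For every large enough integer $\theta$, a given diffuse measure is an average of Cantor measures of step $\theta$.
\end{lemma}

\begin{proof}
Take $e^\theta\ge4C^2$, with $C$ as in Definition \ref{def: diffuse}. Associate to each atom the smallest closed interval carrying the conditional law of $S$. Given an atom of $\cP_{j\theta}$, order the atoms of $\cP_{(j+1)\theta}$ inside it by the left endpoints of their intervals. Represent them, in this order, by consecutive segments of $[0,1)$ whose lengths are their conditional probabilities. Choose $v$ uniformly in $[0,1/2)$ and keep the two atoms corresponding to $v$ and $v+1/2$.

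The atoms between these two, both included, have total probability at least $1/2$. The two intervals are therefore at distance at least
\[ C^{-1}e^{-j\theta}-2Ce^{-(j+1)\theta}\ge (2C)^{-1}e^{-j\theta}. \]
Start from a random atom of $\cP_0$ and repeat this choice independently in every atom that is kept. We obtain a random binary tree, which defines a Cantor map. A uniformly chosen branch of this random tree has the law of the original sequence of atoms.
\end{proof}

\subsection{A law of large numbers}

Put $N_L=L(L-1)/2$, so that $N_{L+1}-N_L=L$.

\begin{lemma}\label{lemma: LLN}
Let $y:\Omega\to\tH$ satisfy $\dist(y(\omega),y(\omega'))\ll e^{-j\theta}$ for $\omega\sim_j\omega'$. Given a bounded Lipschitz function $\psi$ on $\cH$, let $\psi_L$ be the average of $\psi(g_ty)$ over $t\in[N_L\theta,N_{L+1}\theta]$, and let $\overline\psi_L=\E[\psi_L\mid\cF_{N_L}]$. Then almost surely
\[ \frac1{N_{L+1}\theta}\int_0^{N_{L+1}\theta}\psi(g_ty)\dd t-\frac{1}{N_{L+1}}\sum_{l\le L}l\,\overline\psi_l\longrightarrow0 . \]
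\end{lemma}

\begin{proof}
Since $g_t$ is $e^t$-Lipschitz, $\psi_l=\E[\psi_l\mid\cF_{N_{l+1}}]+O(1/l)$. The variables $l(\E[\psi_l\mid\cF_{N_{l+1}}]-\overline\psi_l)$ are martingale differences of size $O(l)$. By Azuma's inequality their sum over $l\le L$ is almost surely $o(L^2)$.
\end{proof}

\section{Recurrence for Cantor measures on horocycles}\label{sec: recurrence}

In this section we prove the following statement.

\begin{proposition}\label{prop: recurrence}
Let $x\in\cH$ and let $S$ be a Cantor map. For almost every $\omega$, every limit measure of $u(S(\omega))x$ is a probability measure and gives no mass to any affine invariant submanifold that does not contain $x$.
\end{proposition}

We use this special case of the non-divergence theorem of Minsky and Weiss.

\begin{thm}[{\cite[Theorem 6.10]{MW02}, \cite[Theorem 9.1]{MW14}}]\label{thm: MW}
There is $\rho_0=\rho_0(\cH)>0$ with the following property. Let $\sigma$ be a probability measure on an interval $J$ with $\sigma([s-r,s+r])\asymp(r/|J|)^\delta$ for all $s$ in its support and $r\le|J|$, where $\delta>0$. Suppose that every saddle connection of $x$ has length at least $\rho_0$ on $u(s)x$ for some $s\in J$. Then
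\[ \sigma\{s:\sys(u(s)x)<\eps\}\le C\eps^{\alpha},\qquad\forall\,\eps>0, \]
where $C,\alpha>0$ depend only on $\cH$, $\delta$ and the implied constants.
\end{thm}

Let $\theta$ be the step of $S$. Put $y=u(S(\omega))x$ and $x_j=g_{j\theta}u(S(\omega^{(j)}))x$. Then $g_{j\theta}y=u(s_j)x_j$. Given $\cF_j$, the law of $s_j$ is a Cantor measure with uniform constants, carried by a fixed interval $J\supset[-1,1]$. Every saddle connection has length $\gg e^{t/2}\sys(x_j)$ on $g_tu(s)x_j=u(e^ts)g_tx_j$ for some $s\in J$. Theorem \ref{thm: MW} on the interval $e^tJ$ gives
\begin{equation}\label{eq: nondiv}
\PP\bigl(\sys(g_tu(s_j)x_j)<\eps\mid\cF_j\bigr)\le C\eps^\alpha\qquad\text{whenever } e^{t/2}\sys(x_j)\ge C.
\end{equation}

Now fix an affine invariant submanifold $\cN\not\ni x$, and consider the height function $h=-\log\min(1,\dist(\cdot,\cN))$. It is finite on $Gx$ and satisfies $|h(gz)-h(z)|\le2\log\norm{g}$. In particular $|h(x_{j+1})-h(x_j)|\le C_1$ for some constant $C_1$. The following lemma is a logarithmic variant of the isolation argument in \cite{EMM}.

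\begin{lemma}\label{lemma: drift}
There is $\kappa>0$ such that for every compact $K\subset\cH$ there are $T\in\N$ and $h_0>0$ with
\[ \E[h(x_{j+T})\mid\cF_j]\le h(x_j)-\kappa T\qquad\text{whenever } x_j\in K\text{ and }h(x_j)\ge h_0. \]
\end{lemma}

\begin{proof}
Let $K_0=\{\sys\ge\eps_0\}$, where $C\eps_0^\alpha\le1/4$. Write $s=s_j$ and $y'=g_{T\theta}u(s)x_j$. Let $\tau$ be the time spent in $K_0$ by the orbit from $u(s)x_j$ to $y'$. By \eqref{eq: nondiv}, $\E[\tau\mid\cF_j]\ge T\theta/2$ if $T$ is large in terms of $K$.

Lift $x_j$ to $\tH$ and let $(A,B)$ be its periods. In a ball around $x_j$ whose radius depends only on $K$, the preimage of $\cN$ is given by $O_K(1)$ subspaces $V_i$. For each of them,
\[ \dist(x_j,\cN)\ll_K\max(\norm{A+V_i}_{x_j},\norm{B+V_i}_{x_j}). \]
Let $z'$ be a point of the preimage of $\cN$ nearest to $y'$, and let $z=u(-s)g_{-T\theta}z'$. Take $h_0$ large in terms of $K$ and $T$. Then $z$ lies in the above ball, so $A_z,B_z\in V_i$ for some $i$, and hence $A_{z'}\in V_i$. Moreover the orbit from $u(s)z$ to $z'$ stays at distance less than $1$ from the orbit from $u(s)x_j$ to $y'$. Apply \eqref{eq: gap3} along it to $w=A_{y'}-A_{z'}$. Since $A_{y'}=e^{T\theta/2}(A+sB)$, we get
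\[ \min_i\norm{A+sB+V_i}_{x_j}\ll e^{-\kappa_0\tau}\dist(y',\cN), \]
where $\kappa_0>0$ depends only on $K_0$.

For vectors $a,b$ in a normed space there is $s^*\in\R$ such that
\[ \norm{a+sb}\gg\min(1,|s-s^*|)\max(\norm a,\norm b),\qquad \forall\, s\in J; \]
one may take a minimizer of the left side over $\R$. By Ahlfors regularity, the conditional expectation of $\log^+(1/|s-s^*|)$ is bounded uniformly in $s^*$. Applying this in each $H/V_i$, and using $h(x_{j+T})=h(y')+O(1)$, we obtain
\[ \E[h(x_{j+T})\mid\cF_j]\le h(x_j)-\kappa_0T\theta/2+O_K(1). \]
The lemma follows with $\kappa=\kappa_0\theta/4$ and $T$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: recurrence}]
By \eqref{eq: nondiv} with $j=0$ and the Borel--Cantelli lemma, almost surely $\sys(x_j)\gg j^{-2/\alpha}$ for all large $j$. So \eqref{eq: nondiv} applies to $j=N_L$ and all $t\ge C'\log L$, for some constant $C'$. For $\psi=\min(1,\dist(\cdot,\{\sys\ge\eps\}))$ this gives $\overline\psi_L\le C\eps^\alpha+o(1)$. By Lemma \ref{lemma: LLN}, there is almost surely no escape of mass.

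By countability, it remains to treat a single $\cN$. Take $K,T,h_0$ as in Lemma \ref{lemma: drift}. For $h_1\ge h_0$ put $f_j=\max(h(x_j)-h_1,0)$. Then
\[ \frac1T\E[f_{j+T}-f_j\mid\cF_j]\le-\kappa 1_{\{h(x_j)>h_1+C_1T\}}+(\kappa+C_1)1_{\{x_j\notin K\}}+C_11_{\{|h(x_j)-h_1|\le C_1T\}}. \]
The sums $\sum_{j<N}(f_{j+T}-f_j)$ are bounded below and have bounded terms. Apply the martingale law of large numbers in each residue class modulo $T$. It shows that the Ces\`aro averages of the left side almost surely have non-negative lower limit.

Now average over $h_1=h_0+3iC_1T$, $0\le i<m$. The last events are disjoint for these values. Hence the upper density of $\{j:h(x_j)>h_0+3mC_1T\}$ is at most $C_1/(\kappa m)$ plus $1+C_1/\kappa$ times the upper density of $\{j:x_j\notin K\}$. Since $\kappa$ does not depend on $K$, this is arbitrarily small for large $K$ and $m$. So no limit measure charges $\cN$.
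\end{proof}

\section{Proof of Theorems \ref{thm: iet} and \ref{thm: directions}}\label{sec: main}

Let $I$ be a compact interval and $\theta:I\to\R_{>0}$ a Lipschitz function. We consider Borel maps $y:I\times\Omega\to\tH$ with periods $(A(c,\omega),B(c))$, where $B$ does not depend on $\omega$. For $\omega\sim_j\omega'$ we put
\[ d_j(c)=d_j(c;\omega,\omega')=e^{j\theta(c)}\ip{A(c,\omega),A(c,\omega')}. \]
If $y(c,\omega')=u(s)y(c,\omega)$, then $d_j(c)=e^{j\theta(c)}s$. In general $d_j(c)$ measures the displacement along $U$ seen at time $j\theta(c)$.

\begin{definition}
The map $y$ is a \emph{transversal family} with constant $C_0$ if the following hold for all $j\ge0$ and $\omega\in\Omega$.
\begin{itemize}
\item[(T1)] $\dist(y(c,\omega),y(c,\omega'))\le C_0e^{-j\theta(c)}$ for all $c\in I$ and $\omega'\sim_j\omega$.
\item[(T2)] For all $\omega'\sim_j\omega$, the function $d_j$ is bounded by $C_0$ and is $C_0$-Lipschitz.
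\item[(T3)] Let $c,c'\in I$ and $v,v'>0$. With probability at least $C_0^{-1}$, a random $\omega'\sim_j\omega$ satisfies
\[ |v\,d_j(c)-v'd_j(c')|\ge C_0^{-1}\bigl(|v-v'|+\min(v,v')|c-c'|\bigr). \]
\end{itemize}
\end{definition}

Condition (T3) says that a change of parameter cannot be undone by a dilation.

\begin{thm}\label{thm: invariance}
Let $y$ be a transversal family. Let $\eta$ be a probability measure on $I$ with $\eta(J)\ll|J|^\alpha$ for some $\alpha>0$ and all intervals $J$. Suppose that for $\eta\otimes\PP$-almost every $(c,\omega)$, all limit measures of $y(c,\omega)$ are probability measures. Then for almost every $(c,\omega)$ they are all $U$-invariant.
\end{thm}

This theorem is proved in Section \ref{sec: invariance}. We will verify (T3) with the following criterion.

\begin{lemma}\label{lemma: Wronskian}
Let $f_1,f_2$ be $C^1$ functions whose Wronskian does not vanish at $c_0$. There is $\delta>0$ such that, for $I\subset[c_0-\delta,c_0+\delta]$, the following condition implies \textup{(T3)} for some $C_0$. There is $p>0$ such that for all $j$, $\omega$ and $i\in\{1,2\}$, with probability at least $p$ over $\omega'\sim_j\omega$, one has $d_j=m\tilde f_i$ for a constant $m$ with $|m|\ge p$ and a function $\tilde f_i$ with $\norm{\tilde f_i-f_i}_{C^1(I)}\le\delta$.
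\end{lemma}

\begin{proof}
Assume $v'\le v$. For any such $\tilde f_1,\tilde f_2$ there are $c_1,c_2\in I$ with
\[ v\tilde f_i(c)-v'\tilde f_i(c')=(v-v')\tilde f_i(c)+v'(c-c')\tilde f_i'(c_i). \]
For small $\delta$, the matrix with rows $(\tilde f_i(c),\tilde f_i'(c_i))$ has bounded inverse. So the inequality in (T3) cannot fail both at a point of the first event and at a point of the second. It therefore holds on all of one of them.
\end{proof}

We also use the following consequence of Theorem \ref{thm: EM}:
\begin{itemize}
\item[$(*)$] If every limit measure of $y$ is a $U$-invariant probability measure giving no mass to the affine invariant submanifolds that do not contain $y$, then $y$ is generic for $m_y$.
\end{itemize}
Indeed, such a measure is $g_t$-invariant, so it is a countable combination of affine measures supported in $\overline{Gy}$. Only $m_y$ has $y$ in its support.

\begin{proof}[Proof of Theorem \ref{thm: directions} assuming Theorem \ref{thm: invariance}]
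There are countably many strata, so we may fix $\cH$. The set $\mathcal E$ of parameters for which the conclusion fails for some $x\in\cH$ is analytic. Suppose that it has positive dimension. By Frostman's lemma it carries a compactly supported probability measure $\eta$ with $\eta(J)\ll|J|^\alpha$. We may restrict $\eta$ to a small interval $I$ around a point of its support. By the Jankov--von Neumann selection theorem, there is a Borel map $c\mapsto x_c\in\tH$ such that the conclusion fails for $x_c$, for $\eta$-almost every $c$. We show that it holds for $x_c$, for $\eta$-almost every $c$.

In case (1), let $\theta(c)=\log(1/c)$ and $y(c,\omega)=u(\sum_i\omega_ic^{i-1})x_c$. Then
\[ d_j(c)=\sum_{i\ge1}(\omega'_{j+i}-\omega_{j+i})c^{i-1}, \]
and (T1), (T2) are clear. Apply Lemma \ref{lemma: Wronskian} with $f_1=1$ and $f_2=c$. The $i$-th event is that $j+i$ is the only position up to $j+k_0$ where $\omega$ and $\omega'$ differ, with $k_0$ a large constant.

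In case (2), by Lemma \ref{lemma: decomposition} and Fubini's theorem, we may assume that $\sigma_1,\sigma_2$ are the laws of Cantor maps $S_1,S_2$ of a common step $\theta$. Use the alphabet $\{0,1\}^2$, and let $S_i$ act on the $i$-th coordinate sequence. Put $y(c,\omega)=u(S_1(\omega)+cS_2(\omega))x_c$. Then
\begin{equation}\label{eq: deltas}
d_j(c)=\delta_1+c\delta_2,\qquad\text{where } \delta_i=e^{j\theta}(S_i(\omega')-S_i(\omega)).
\end{equation}
Again (T1), (T2) are clear, and Lemma \ref{lemma: Wronskian} applies with $f_1=1$ and $f_2=c$. This time the $i$-th event is that the $i$-th coordinate sequences differ in position $j+1$, while the other coordinate sequences agree up to position $j+k_0$.

In both cases, Proposition \ref{prop: recurrence} applies for each fixed $c$; in case (2) we also fix $S_2$. Together with Theorem \ref{thm: invariance} and $(*)$, it shows that almost every $y(c,\omega)$ is generic for $m_{x_c}$. This is the required contradiction.
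\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: iet} assuming Theorem \ref{thm: invariance}]
Identify $H$ with $\R^d$ by evaluation on the sides, so that the suspension has periods $(\lambda,\bb)$ before rescaling. For $i<j$, we have $\ip{e_j,e_i}=1$ if $\pi(i)>\pi(j)$, and $\ip{e_j,e_i}=0$ otherwise. Put $q_i(\lambda)=\ip{\lambda,e_i}$. The form $q_1(\lambda)=\sum_{\pi(j)<\pi(1)}\lambda_j$ is positive and does not involve $\lambda_1$.

Suspension data form a convex set. Hence, up to the flow $g_t$, any two suspensions of $\lambda$ are joined by a stable path. It is therefore enough to treat one $\bb$. Almost every $\lambda^0$ has rationally independent coordinates, and we may work in a small box around such a point.

\smallskip
\emph{Step 1: a convenient suspension.} By \cite{Keane}, the vertical foliation of $x(\lambda^0,\bb)$ is minimal and has no saddle connection. By \cite[Theorem 1.2]{MW14}, the period map sends the marked surfaces of arbitrary area with this vertical foliation homeomorphically onto $\mathbb A\times\mathbb B$. Here $\mathbb A$ is the cone of classes of transverse measures, and
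\[ \mathbb B=\{B\in H:\ip{A,B}>0\text{ for all }A\in\mathbb A\}. \]
By minimality $\mathbb A\subset\R^d_{>0}$, so $e_1\in\mathbb B$. Thus the segment from $(\lambda^0,\bb)$ to $(\lambda^0,e_1)$ lifts to a path of marked surfaces. The path is compact and the period map is a local homeomorphism. So the lift extends continuously to the segments from $(\lambda,\bb)$ to $(\lambda,e_1)$, for all $\lambda$ in a small box.

Rescaling horizontally, we get a smooth family $y(\lambda)\in\tH$ with periods $(\lambda/q_1(\lambda),e_1)$. Up to the flow $g_t$, it is joined to $x(\lambda,\bb)$ by a stable path. It suffices to prove that $y(\lambda)$ is generic for $m_\pi$.

\smallskip
\emph{Step 2: recurrence.} By Lemma \ref{lemma: decomposition}, and after passing to cylinders, we may assume that the $\sigma_i$ are Cantor measures of a common step $\theta$ and that $\sigma$ is supported in the box. We have $y(\lambda+se_1)=u(s/q_1(\lambda))y(\lambda)$. So Proposition \ref{prop: recurrence} applies in the variable $\lambda_1$. Also $\sigma$ gives no mass to proper subspaces. By Theorem \ref{thm: EM} it follows that $m_{y(\lambda)}=m_\pi$ almost surely. By $(*)$, only $U$-invariance remains to be shown.

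\smallskip
\emph{Step 3: transversality.} Choose $i$ with $\ip{e_i,e_1}\ne0$. The inversion graph of an irreducible permutation is connected. So there is $k\notin\{1,i\}$ such that $\ip{e_k,e_1}$ and $\ip{e_k,e_i}$ are not both zero. Then
\[ q_1^2\,\frac{\partial}{\partial\lambda_k}\Bigl(\frac{q_i}{q_1}\Bigr)=\ip{e_k,e_i}q_1-\ip{e_k,e_1}q_i \]
is a nonzero integral linear form, as one sees from the coefficients of $\lambda_i$ and $\lambda_1$. Hence it does not vanish at $\lambda^0$.

Write $\lambda_1=S_1(\omega)$, $\lambda_i=S_2(\omega)$ and $\lambda_k=c$, and fix the other lengths. Let $\lambda'$ correspond to $(c,\omega')$. With $\delta_1,\delta_2$ as in \eqref{eq: deltas},
\[ d_j(c)=\frac{e^{j\theta}\ip{\lambda,\lambda'}}{q_1(\lambda)q_1(\lambda')}=\delta_1\frac1{q_1(\lambda')}+\delta_2\frac{q_i(\lambda)}{q_1(\lambda)q_1(\lambda')}. \]
Conditions (T1) and (T2) hold by smoothness. Let $f_1,f_2$ be the restrictions of $1/q_1$ and $q_i/q_1^2$ to the line $\lambda^0+\R e_k$. Their Wronskian does not vanish at $\lambda^0$. If the box is small enough, Lemma \ref{lemma: Wronskian} applies with the same events as for \eqref{eq: deltas}. Theorem \ref{thm: invariance} with $\eta=\sigma_k$ now gives $U$-invariance.
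\end{proof}

\section{Proof of Theorem \ref{thm: invariance}}\label{sec: invariance}

Fix $z\in\R$ and a compactly supported Lipschitz function $f$ on $\cH$. Put $\varphi=f\circ u(z)-f$. By separability, it suffices to show that the averages of $\varphi$ along almost every orbit tend to zero.

\subsection{Reduction to finite time}

\begin{proposition}\label{prop: finite}
Fix $I,\Omega,\theta,C_0$ and $\alpha>0$. Let $L\to\infty$ along a sequence of integers. For each $L$, let $y$ be a transversal family with these data, and let $\eta$ be a probability measure on $I$ with $\eta(J)\le L^3|J|^\alpha$ for all intervals $J$. Let $\nu_L$ be the law on $\cH$ of $g_ty(c,\omega)$, where $(c,\omega)$ has law $\eta\otimes\PP$ and $t$ is uniform in $[0,L\theta(c)]$. If $(\nu_L)$ is tight, then $\nu_L(\varphi)\to0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm: invariance} assuming Proposition \ref{prop: finite}]
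Let $\eps>0$. Choose compact sets $K_m$, and put $\chi_m=\min(1,\dist(\cdot,K_m))$, so that with probability at least $1-\eps$,
\begin{equation}\label{eq: tight}
\limsup_{T\to\infty}\frac1T\int_0^T\chi_m(g_ty)\dd t\le\frac{\eps}{m2^m},\qquad\forall\,m\ge1 .
\end{equation}
There is $m_0$ such that for all $L\ge m_0$ and all data as in Proposition \ref{prop: finite},
\begin{equation}\label{eq: uniform}
\nu_L(\chi_m)\le1/m\ \text{ for all }m\le m_0\quad\Longrightarrow\quad|\nu_L(\varphi)|\le\eps .
\end{equation}
Otherwise, counterexamples for $m_0=1,2,\dots$ would form a tight sequence.

For a word $\mathbf w$ of length $N_L$, the map $(c,\omega)\mapsto g_{N_L\theta(c)}y(c,\mathbf w\omega)$ is a transversal family with the same constant. In the notation of Lemma \ref{lemma: LLN}, let $E_L^\pm(\mathbf w)$ be the set of $c$ such that, given $\mathbf w$, we have $\pm\overline\varphi_L>\eps$ and $\overline{(\chi_m)}_L\le1/m$ for all $m\le m_0$. Then $\eta(E^\pm_L(\mathbf w))\le L^{-2}$ for large $L$. If not, the normalized restriction of $\eta$ to this set would contradict \eqref{eq: uniform}.

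By the Borel--Cantelli lemma, almost surely every large $L$ satisfies either $|\overline\varphi_L|\le\eps$, or $\overline{(\chi_m)}_L>1/m$ for some $m\le m_0$. Give the index $L$ weight $L$. On the event \eqref{eq: tight}, Lemma \ref{lemma: LLN} and Markov's inequality show that the indices of the second kind have upper density at most $\eps$. By Lemma \ref{lemma: LLN} again, the averages of $\varphi$ are asymptotically at most $\eps(1+\norm{\varphi}_\infty)$ in absolute value. Let $\eps\to0$.
\end{proof}

The rest of the section proves Proposition \ref{prop: finite}. The symbol $o(1)$ refers to $L\to\infty$. A property holds \emph{with high probability} on an event if the part of the event where it fails has probability $o(1)$.

\subsection{The orbit carries little information about the parameter}

Put $j_0=\lceil\log L\rceil$, and
\[ y_j=g_{j\theta(c)}y(c,\omega),\qquad x_j=g_{j\theta(c)}y(c,\omega^{(j+j_0)}). \]
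By (T1), the orbits of $y(c,\omega)$ and $y(c,\omega^{(j+j_0)})$ stay at distance $o(1)$ until they reach $y_j$ and $x_j$.

Choose a Borel set $\cD\subset\tH$ which meets every $\Gamma$-orbit and is relatively compact over compact subsets of $\cH$. Choose $\beta_j\in\Gamma$, as a Borel function of $x_j$, with $\beta_jx_j\in\cD$. Let $(A_j,B_j)$ be the periods of $\beta_jy_j$. Let $\gamma_{j,k}$ be the integer matrix by which $\beta_k\beta_j^{-1}$ acts on $H$. Thus
\begin{equation}\label{eq: cocycle}
A_k=e^{(k-j)\theta(c)/2}\gamma_{j,k}A_j,\qquad B_k=e^{-(k-j)\theta(c)/2}\gamma_{j,k}B_j .
\end{equation}
Call $j$ \emph{tame} if the norms $\norm{\cdot}_{\beta_jy_j}$ and $|\cdot|$ agree up to a factor $L$. Put $\xi_{j,k}=\gamma_{j,k}$ if $j$ and $k$ are tame, and $\xi_{j,k}=*$ otherwise. By \eqref{eq: norms}, for $n\ge\log L$ the variable $\xi_{j,j+n}$ takes at most $e^{Cn}$ values.

Let $a$ be uniform in $\{0,\dots,L-1\}$ and independent of $(c,\omega)$. By tightness, $a$ is tame with high probability. Shifting $a$ by $o(L)$ changes its law by $o(1)$ in total variation.

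\begin{lemma}\label{lemma: information}
There are $\eps=o(1)$ and an integer $n\in[L^{1/4},L^{1/2}]$ such that for all $M\in[0,n]$,
\[ \sI\bigl(\lfloor e^Mc\rfloor\,;\,(\xi_{a,a+n},\xi_{a+n,a+2n})\mid a,\omega\bigr)\le\eps n. \]
\end{lemma}

\begin{proof}
Put $\mathsf h(n)=n^{-1}\sH(\xi_{a,a+n}\mid a,\omega)\in[0,C]$, and fix $q\in\N$. By telescoping, one of the numbers $n=(2q)^i\lceil L^{1/4}\rceil$, $0\le i<q$, satisfies $\mathsf h(n)-\mathsf h(2qn)\le C/q$.

Write $\hat c=\lfloor e^Mc\rfloor$ and $\Xi_j=(\xi_{j,j+n},\xi_{j+n,j+2n})$. With high probability the times $a+in$, $0\le i\le2q$, are all tame. In that case $\xi_{a,a+2qn}$ is determined by $\Xi_a,\Xi_{a+2n},\dots,\Xi_{a+2(q-1)n}$. By Fano's inequality and subadditivity,
\[ 2qn\,\mathsf h(2qn)\le\sH(\hat c)+q\,\sH(\Xi_a\mid\hat c,a,\omega)+o(n). \]
Also $\sH(\hat c)\ll n$ and $\sH(\Xi_a\mid a,\omega)\le2n\,\mathsf h(n)+o(n)$. Hence
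\[ \sI(\hat c;\Xi_a\mid a,\omega)\le 2n\bigl(\mathsf h(n)-\mathsf h(2qn)\bigr)+O(n/q)+o(n)\le O(n/q)+o(n). \]
Now let $q$ tend to infinity slowly enough with $L$.
\end{proof}

From now on $a$ is uniform in $\{n,\dots,n+L-1\}$, so that the lemma applies to $\Xi=(\xi_{a-n,a},\xi_{a,a+n})$. We may assume $\eps\ge1/\log L$. We set
\[ M=\eps^{1/2}n,\qquad R=\eps^{1/4}n,\qquad \tau=\eps^{1/8}n,\qquad k=\eps^{-1/8}. \]
In the list $k,\ \log L,\ \eps n,\ M,\ R,\ \tau,\ n$, all terms tend to infinity and each is negligible compared with the next. Moreover $kM/R\to0$.

\subsection{Local distributions}

Fix a compact set $K\subset\cH$, and let $K'$ be its closed $1$-neighborhood. Implied constants may now depend on $K$. Let $\cG$ be the event that $x_a\in K$ and that the backward orbit of $x_a$ of duration $n\theta(c)$ spends time at least $\tau$ in $K'$.

With high probability on $\{x_a\in K\}$, the event $\cG$ holds and the orbit from $y_a$ to $y_{a+n}$ also spends time at least $\tau$ in $K'$. To see this, fix $(c,\omega)$ and consider the indices $j$ with $x_j\in K$ in an interval of length $n$. Each of them contributes a definite amount of time in $K'$. So both properties hold at all of them except the first and last $O(\tau)$, and $\tau=o(n)$.

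Cover the part of $\cD$ over $K$ by finitely many relatively compact period charts. We take each chart to be the area one locus in a product of two balls in $H$, and we arrange that every point lies in some chart at a definite distance from its boundary. Fix a maximal $e^{-3M}$-separated subset of the unit sphere of $H$. On $\cG$ we have $|A_a|\asymp|B_a|\asymp1$, and we define:
\begin{itemize}
\item the \emph{label} $\Lambda=(\iota,b)$, where $\iota$ is such a chart for $\beta_ax_a$, and $b$ is a point of the separated set nearest to $B_a/|B_a|$;
\item the \emph{hidden variable} $W=(v,\lfloor e^{3M}c\rfloor)$, where $v$ is $|B_a|^2$ rounded up to a multiple of $e^{-3M}$;
\item the \emph{position} $P=A_a/\ip{A_a,b}\in H$.
\end{itemize}
Outside $\cG$ we put $\Lambda=W=*$ and $P=0$. Given $a$, the event $\cG$ and the variables $\beta_a,B_a,\Lambda,W$ depend only on $c$ and the first $a+j_0$ letters of $\omega$. On $\cG$,
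\begin{equation}\label{eq: approx}
B_a=v^{1/2}b+O(e^{-3M}),\qquad\ip{A_a,b}=v^{-1/2}+O(e^{-3M}).
\end{equation}

To look at $P$ at a given scale without boundary effects, we add noise. Let $(Y_h)_{h\ge0}$ be an independent Cauchy process in $H$. It has stationary independent increments, and $Y_h$ has the law of $hY_1$. The density $p_h$ of $Y_h$ is the Poisson kernel, which satisfies
\begin{equation}\label{eq: Harnack}
|\nabla\log p_h|\ll1/h .
\end{equation}
Let $r$ be uniform in $[R,2R]$ and independent of everything else. The \emph{fine} and \emph{coarse} observations of $P$ are
\[ X=P+Y_{e^{-r-k}},\qquad V=P+Y_{e^{-r+k}} . \]

For fixed $a,r,\omega$, let $\rho^\omega(\Lambda,V)$ be the conditional law of $X$ given $(\Lambda,V)$. Let $\rho^\omega(\Lambda,W,V)$ be its conditional law given $(\Lambda,W,V)$. Bayes' formula defines these for every value of $V$: one multiplies the law of $X$ given $\Lambda$, respectively given $(\Lambda,W)$, by $p_h(V-X)$ with $h=e^{-r+k}-e^{-r-k}$, and normalizes. By \eqref{eq: Harnack},
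\begin{equation}\label{eq: continuity}
\text{changing $V$ by $O(e^{-r})$ changes these laws by $O(e^{-k})$ in total variation.}
\end{equation}
Define
\[ \mathsf e(\omega,c,Y)=\norm{\rho^\omega(\Lambda,W,V)-\rho^\omega(\Lambda,V)}_{\mathrm{TV}},\qquad \mathsf e^*=\sup_{j}\E[\mathsf e\mid\cF_j,c,Y,a,r]. \]

\begin{lemma}\label{lemma: independence}
Both $\mathsf e$ and $\mathsf e^*$ tend to zero in probability.
\end{lemma}

\begin{proof}
The function $\mathsf J(s)=\sI(W;P+Y_{e^{-s}}\mid\Lambda,a,\omega)$ is non-decreasing and bounded by $\sH(W)\ll M$. Since $V$ is obtained from $X$ by adding independent noise,
\[ \sI(W;X\mid V,\Lambda,a,r,\omega)=\frac1R\int_R^{2R}\bigl(\mathsf J(s+k)-\mathsf J(s-k)\bigr)\dd s\ll\frac{kM}R=o(1). \]
Pinsker's inequality gives $\E[\mathsf e]=o(1)$. Doob's maximal inequality gives the claim for $\mathsf e^*$.
\end{proof}

Let $(c',Y')$ be a conditionally independent copy of $(c,Y)$ given $(a,r,\omega,\Lambda,V)$. The two samples have the same label and the same coarse observation. Each of them has the original joint law with $(a,r,\omega)$.

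\begin{lemma}\label{lemma: separation}
With high probability on $\cG$, we have $|c-c'|>e^{-M}$.
\end{lemma}

\begin{proof}
We first show that $\Xi$ almost determines $\Lambda$ and $P$. With high probability on $\cG$, the times $a-n$, $a$ and $a+n$ are tame, and both orbit segments between them spend time at least $\tau$ in a fixed compact set. Assume this, and let $\gamma=\gamma_{a-n,a}$.

By \eqref{eq: gap2}, $\gamma$ maps the unit ball to within $O(L^2e^{n\theta(c)/2-\kappa\tau})$ of $\R B_a$. By \eqref{eq: cocycle}, $\norm\gamma\gg e^{n\theta(c)/2}/L$. So a longest axis of the image of the unit ball makes an angle $O(L^3e^{-\kappa\tau})\le e^{-3R}$ with $\R B_a$. In the same way, by \eqref{eq: gap3}, $\gamma_{a,a+n}^{-1}$ determines $\R A_a$ up to an angle $e^{-3R}$. Thus $\Xi$ determines a list of $O(1)$ pairs $(\Lambda_0,P_0)$, one of which satisfies $\Lambda_0=\Lambda$ and $|P_0-P|\ll e^{-3R}$.

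Pick a pair at random from this list. Sample $c''$ from the conditional law of $c$ given $a,r,\omega$, $\Lambda=\Lambda_0$ and $V=P_0$, taking any value if $\Lambda_0$ cannot occur. This law has density proportional to $1_{\{\Lambda=\Lambda_0\}}\,p_{e^{-r+k}}(P_0-P)$ with respect to $\eta$.

Fix $Q\ge1$. Outside an event of probability $O(1/Q)$ we have $|V-P|\le Qe^{-r+k}$. If in addition the right pair was picked, then by \eqref{eq: Harnack} the conditional law of $c''$ dominates $e^{-O(Q)}$ times that of $c'$. Therefore
\begin{equation}\label{eq: guess}
\PP(\cG,\ |c-c'|\le e^{-M})\le e^{O(Q)}\,\PP(|c-c''|\le e^{-M})+O(1/Q)+o(1).
\end{equation}

The variable $c''$ is built from $(\Xi,a,\omega)$ and independent randomness. It yields a guess for $\hat c=\lfloor e^Mc\rfloor$ which is correct with probability $p\ge\frac13\PP(|c-c''|\le e^{-M})$. The variable $\hat c$ is independent of $(a,\omega)$, and its atoms have mass at most $L^3e^{-\alpha M}$. Apply the data processing inequality to the event of a correct guess. With Lemma \ref{lemma: information}, it gives
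\[ p\,(\alpha M-3\log L)-\log2\le\sI(\hat c;\Xi\mid a,\omega)\le\eps n . \]
So $p=o(1)$. Let $L\to\infty$ and then $Q\to\infty$ in \eqref{eq: guess}.
\end{proof}

\subsection{Changing the future}

For a measure $\rho$ on $H$, let $\rho+\Delta$ denote its translate by $\Delta\in H$. We write $\rho\approx\rho'$ if the total variation distance is $o(1)$.

\begin{lemma}\label{lemma: translation}
With high probability on $\cG$, there is $\zeta\asymp e^{-r}$ such that
\[ \rho^\omega(\Lambda,V)+\zeta b\approx\rho^\omega(\Lambda,V). \]
\end{lemma}

\begin{proof}
By Lemmas \ref{lemma: independence} and \ref{lemma: separation}, we may assume that $|c-c'|>e^{-M}$, and that $\mathsf e$ and $\mathsf e^*$ are $o(1)$ for both samples. Let $W'$ be the hidden variable of the second sample, and $v'$ its first component.

\smallskip
\emph{Step 1: the branching time.} For $j\ge0$ put
\[ v_j=ve^{-j\theta(c)},\qquad v_j'=v'e^{-j\theta(c')},\qquad m_j=|v_j-v_j'|+\min(v_j,v_j')|c-c'| . \]
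Then $e^{-M}\max(v_j,v_j')\le m_j\ll\max(v_j,v_j')$. Since $\theta$ is Lipschitz, $m_{j+1}\asymp m_j$. Also $m_0\ge e^{-r}$ and $m_j\to0$. So we can fix $j$ with $m_j\asymp e^{-r}$. For this $j$ we have $v_j,v_j'\ll e^{M-r}$ and $j\asymp R$. In particular $j\ge j_0$.

\smallskip
\emph{Step 2: a new future acts by a translation.} Let $\omega'\sim_{a+j}\omega$. Write $d=d_{a+j}(\cdot\,;\omega,\omega')$, and put
\[ \Delta=v_jd(c)\,b,\qquad\Delta'=v_j'd(c')\,b. \]
Replacing $\omega$ by $\omega'$ does not change $\beta_a$, $B_a$, the label or the hidden variable of any parameter. We claim that every $\tilde c$ with label $\Lambda$ and hidden variable $W$ satisfies
\begin{equation}\label{eq: shift}
P(\tilde c,\omega')=P(\tilde c,\omega)+\Delta+o(e^{-r-k}).
\end{equation}

Write $\tilde\theta=\theta(\tilde c)$, $A=A(\tilde c,\omega)$ and $A'=A(\tilde c,\omega')$. The vector $w=A'-A-\ip{A,A'}B(\tilde c)$ satisfies $\ip{A,w}=0$. By (T1), (T2) and \eqref{eq: norms}, its norm at $y(\tilde c,\omega)$ is $O(e^{-(a+j)\tilde\theta})$. Since $\cG$ holds for $\tilde c$, the orbit up to time $a\tilde\theta$ spends time at least $\tau$ in a fixed compact set. So \eqref{eq: gap1} gives
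\[ A_a(\tilde c,\omega')-A_a(\tilde c,\omega)=e^{-j\tilde\theta}\bigl(d(\tilde c)B_a+O(e^{-\kappa\tau})\bigr). \]
By \eqref{eq: approx}, the right side is $e^{-j\tilde\theta}(v^{1/2}d(\tilde c)b+O(e^{-3M}))$. Its pairing with $b$ is therefore $O(e^{-j\tilde\theta-3M})$. Using \eqref{eq: approx} once more,
\[ P(\tilde c,\omega')-P(\tilde c,\omega)=e^{-j\tilde\theta}\bigl(v\,d(\tilde c)\,b+O(e^{-3M})\bigr). \]
Now $|\tilde c-c|\le e^{-3M}$, both $\theta$ and $d$ are Lipschitz, and $j\ll R$. So this equals $\Delta+O(Re^{-3M}v_j)=\Delta+O(Re^{-2M-r})$, which proves \eqref{eq: shift}.

The density of $X$ given $(\Lambda,W)$ is an average of translates of $p_{e^{-r-k}}$. By \eqref{eq: shift} and \eqref{eq: Harnack}, passing from $\omega$ to $\omega'$ translates this density by $\Delta$, up to a uniform factor $1+o(1)$. Hence
\begin{equation}\label{eq: transport}
\rho^{\omega'}(\Lambda,W,V+\Delta)\approx\rho^\omega(\Lambda,W,V)+\Delta .
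\end{equation}
The same statements hold with $W'$ and $\Delta'$ in place of $W$ and $\Delta$.

\smallskip
\emph{Step 3: comparing the two translations.} By (T2), $|\Delta-\Delta'|\ll m_j$. By (T3), the reverse inequality holds for a proportion at least $C_0^{-1}$ of the $\omega'\sim_{a+j}\omega$. Since $\mathsf e^*=o(1)$ for both samples, Markov's inequality lets us choose $\omega'$ with
\[ |\Delta-\Delta'|\asymp e^{-r},\qquad \mathsf e(\omega',c,Y)=o(1),\qquad \mathsf e(\omega',c',Y')=o(1). \]
By \eqref{eq: shift}, the coarse observation of $(\omega',c,Y)$ is $V+\Delta+o(e^{-r})$. Using \eqref{eq: transport} and \eqref{eq: continuity}, we get
\[ \rho^\omega(\Lambda,V)+\Delta\approx\rho^\omega(\Lambda,W,V)+\Delta\approx\rho^{\omega'}(\Lambda,W,V+\Delta)\approx\rho^{\omega'}(\Lambda,V+\Delta). \]
In the same way, the second sample gives $\rho^\omega(\Lambda,V)+\Delta'\approx\rho^{\omega'}(\Lambda,V+\Delta')$. The two final measures are close by \eqref{eq: continuity}. The lemma follows with $\zeta=|\Delta-\Delta'|$.
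\end{proof}

\subsection{From translations to horocycle invariance}

\begin{proof}[Proof of Proposition \ref{prop: finite}]
Fix $Q\ge1$ and put $t=r-\log Q$. Recall that $R\to\infty$ and $R,n=o(L)$. So for each $c$, the law of $a\theta(c)+t$ is within $o(1)$ in total variation of the uniform law on $[0,L\theta(c)]$. Hence
\begin{equation}\label{eq: time change}
\nu_L(\varphi)=\E[\varphi(g_ty_a)]+o(1).
\end{equation}

Assume that $\cG$ holds. For $x\in H$ with $\ip{x,b}=1$, let $\hat y(x)$ be the surface of the chart $\iota$ with periods $(v^{-1/2}x,v^{1/2}b)$, when there is one. The function $F(x)=f(g_t\hat y(x))$ is defined on a convex set and is $O(e^r/Q)$-Lipschitz. Extend it to $H$ with the same Lipschitz constant and the same bound. It depends only on $r$, $\Lambda$ and $W$.

By \eqref{eq: approx}, one passes from $\beta_ay_a$ to $\hat y(P)$ by a stable path followed by an arc of the flow, both of length $O(e^{-3M})$. Neither is expanded by $g_t$. Moreover
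\[ u(z)g_t\hat y(P)=g_tu(zQe^{-r})\hat y(P)=g_t\hat y(P+sb),\qquad\text{where } s=zQve^{-r}. \]
Thus $\varphi(g_ty_a)=F(P+sb)-F(P)+o(1)$. With high probability $|X-P|=o(e^{-r})$, so
\[ \E[1_\cG\,\varphi(g_ty_a)]=\E\bigl[1_\cG\,(F(X+sb)-F(X))\bigr]+o(1). \]

Condition on $(a,r,\omega,\Lambda,W,V)$. Then $X$ has law $\rho^\omega(\Lambda,W,V)$. By Lemmas \ref{lemma: independence} and \ref{lemma: translation}, with high probability on $\cG$ this law is within $o(1)$ of its translate by $\zeta b$, for some $\zeta\asymp e^{-r}$. Choose an integer $i=O(Q)$ with $|s-i\zeta|\le\zeta$. Replacing $s$ by $i\zeta$ changes $F(X+sb)$ by $O(1/Q)$. The conditional expectation of $F(X+i\zeta b)-F(X)$ is $o(1)$. Together with \eqref{eq: time change}, this gives
\[ \limsup_{L\to\infty}|\nu_L(\varphi)|\le O_K(1/Q)+\norm{\varphi}_\infty\limsup_{L\to\infty}\PP(x_a\notin K). \]
Let $Q\to\infty$, and then let $K$ exhaust $\cH$. By tightness, the right side tends to zero.
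\end{proof}

\end{document}
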